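\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newcommand{\Ren}{\mathcal R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Robust transitivity without singular hyperbolicity in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Morales, Pacifico and Pujals proved that a $C^1$ robustly transitive set with singularities of a three-dimensional flow is a singular-hyperbolic attractor or repeller. We show that this is false in the $C^r$ topology for all large $r$, including $r=\infty$. Every $3$-manifold carries an open set of smooth vector fields with an isolated transitive set which contains a saddle-focus, has no dominated splitting, and is neither an attractor nor a repeller. The set persists because its return map converges to an attracting cycle of a renormalization operator, up to an arbitrarily small error.
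\end{abstract}

\section{Introduction}

A basic problem about flows is to decide which transitive sets survive all small $C^r$ perturbations. In dimension three the work on this problem has been organized around singular hyperbolicity, which is a necessary condition when $r=1$. We show that it is not necessary when $r$ is large.

In what follows $M$ is a closed $3$-manifold and $X_t$ is the flow of a vector field $X$ on $M$. A compact invariant set is {\em transitive} if it is the $\omega$-limit set of one of its points. It is an {\em attractor} if, in addition, it equals $\bigcap_{t>0}X_t(U)$ for some neighborhood $U$, and a {\em repeller} if it is an attractor of $-X$. The {\em homoclinic class} of a hyperbolic periodic orbit is the closure of its transverse homoclinic points. Such a class is transitive, and periodic saddles are dense in it.

\begin{defi}
A compact invariant set $\Lambda$ of $X$ is {\em $C^r$ robustly transitive} if it has a compact neighborhood $U$ such that the set $\Lambda(Y)=\bigcap_{t\in\mathbb R}Y_t(U)$ equals $\Lambda$ for $Y=X$ and is transitive for every $Y$ that is $C^r$ close to $X$.
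\end{defi}

Recall that $\Lambda$ is {\em singular-hyperbolic} if its singularities are hyperbolic and there is a dominated splitting $T_\Lambda M=F^s\oplus F^c$ with $F^s$ contracting and $F^c$ volume expanding. The theorem of Morales, Pacifico and Pujals \cite{MPP} says that a nontrivial $C^1$ robustly transitive set with singularities is a singular-hyperbolic attractor of $X$ or of $-X$. It also says that the singularities are Lorenz-like, so their eigenvalues are real. This extended results of Ma\~n\'e \cite{Ma} and Doering \cite{Do}.

Morales and Pacifico \cite{MP} asked when an attractor is $C^r$ robust, and gave a sufficient condition among singular-hyperbolic attractors with one singularity. Arroyo and Pujals \cite{AP} and Crovisier and Yang \cite{CY} went further within the singular-hyperbolic class. Other robust phenomena with singularities are known in higher dimensions, such as the spiral attractor of Turaev and Shilnikov \cite{TS} and the attractors of \cite{ABMR}. In dimension three, however, the natural candidates fail. The contracting Lorenz attractor is not robust \cite{Ro}, and the spiral sets of Shilnikov loops \cite{Sh} come with homoclinic tangencies \cite{OS}. Our result is the following.

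\begin{maintheorem}\label{thA}
There is an integer $r_0$ with the following property. On every closed $3$-manifold there are a $C^\infty$ vector field $X$, a $C^{r_0}$ neighborhood $\mathcal U$ of $X$ and a compact set $U$ such that, for every $Y\in\mathcal U$:
\begin{enumerate}
\item $\Lambda(Y)=\bigcap_{t\in\mathbb R}Y_t(U)$ is a homoclinic class contained in the interior of $U$;
\item $\Lambda(Y)$ contains exactly one singularity, which is a hyperbolic saddle-focus;
\item $\Lambda(Y)$ is neither an attractor nor a repeller, and $T_{\Lambda(Y)}M$ has no dominated splitting.
\end{enumerate}
In particular, $\Lambda(X)$ is $C^r$ robustly transitive for $r_0\le r\le\infty$.
\end{maintheorem}

Thus each of the conclusions of \cite{MPP} quoted above fails for smooth perturbations. The closed orbits are robustly dense in these sets, which is the property called critical robustness in \cite{MP}. We do not decide whether a $C^r$ robust {\em attractor} must be singular-hyperbolic, and we do not try to make $r_0$ small.

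Here is the idea. The return map near a saddle-focus is close to an infinite-modal map of the kind studied by Pacifico, Rovella and Viana \cite{PRV}. We renormalize it at the successive close returns of a separatrix, in the spirit of Feigenbaum \cite{Fe}. Rescaling expands the constant Taylor coefficient of the global map, and this is what normally makes the recurrence of a separatrix fragile. We choose three kinds of return whose combined effect cancels the expansion, so that the renormalization has an attracting cycle. Its spectrum is read from a Fredholm determinant, a device due in dynamics to Ruelle \cite{Ru}. The returns are also chosen so that every fold of the spiral leaves $U$, while other orbits travel between all scales. These two properties give transitivity.

The three returns are constructed in Section 2 and the attracting cycle in Section 3. Theorem \ref{thA} is proved in Section 4.

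\section{Spiral maps}

For $\alpha,\omega>0$ and $x>0$ put
$$
E=e^{\pi/\omega},\qquad g_\alpha(x)=x^\alpha\sin(\omega\log x),\qquad g=g_1 .
$$
The zeros of $g_\alpha$ are the points $E^n$, $n\in\mathbb Z$, and $g_\alpha(E^nx)=(-1)^nE^{n\alpha}g_\alpha(x)$. Given a function $H$ and an integer $p$, write
$$
G=H\circ g_\alpha,\qquad x_1=H(0),\qquad x_{i+1}=G(x_i),\qquad S=S(H)=G^{p-1}\circ H .
$$
If $x_1,\dots,x_{p-1}>0$, then $S$ is defined near $0$, $S(0)=x_p$ and $G^p=S\circ g_\alpha$. Consider the first $k$ Taylor coefficients at $0$ of $S(H+v)$ as functions of the coefficients of a polynomial $v$ of degree less than $k$. We denote their Jacobian determinant at $v=0$ by $m_k(H)$. For instance,
\begin{equation}\label{m1}
m_1=\sum_{k=1}^{p}\ \prod_{k\le i<p}G'(x_i).
\end{equation}

In this section $\alpha=1$ and, unless stated otherwise, $H(u)=a+\rho u$ with $a,\rho>0$. We put $b=\rho\omega$ and $A(t)=-te^t$. The symbols $o(1)$, $\ll$, $\asymp$ and $\approx$ (ratio tending to $1$) refer to $\omega\to0$. The asymptotic formulas in the next two constructions hold uniformly on fixed complex neighborhoods of the rescaled parameters. They can therefore be differentiated in these parameters.

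Fix $c\in\frac12+2\mathbb N$. For $t$ near $[-1,-\frac14]$ and small $\theta$ we look for $H$ with
\begin{equation}\label{word}
x_2\approx E^{2c},\qquad x_3\approx E,\qquad x_4=e^t,\qquad x_5=\theta .
\end{equation}
Write $\rho=E^c\omega^{-1/2}P$ and $a=bB$. The equations $G(x_3)=x_4$ and $G(x_2)=x_3$ determine $x_3$ and $x_2$ near the zeros $E$ and $E^{2c}$ of $g$. Since $\sin(\omega\log a)\to1$, the two remaining equations read $P^2B=1+o(1)$ and $B=A(t)+o(1)$. They have a solution which is analytic in $(t,\theta,\omega)$, and
\begin{equation}\label{basic}
\begin{gathered}
\rho\approx E^c\omega^{-1/2}A(t)^{-1/2},\qquad a\approx bA(t),\\
G'(x_1)\approx\rho,\qquad G'(x_2)\approx G'(x_3)\approx-b,\qquad G'(x_4)=b(1+t+o(1)).
\end{gathered}
\end{equation}
Put $D=(G^3)'(a)\approx\rho b^2$ and $Q(y)=G^4(a+y)$. For $|y|\ll1/D$ the dominant term of $Q''$ is $G''(x_4)D^2$. Hence
\begin{equation}\label{Q}
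Q(y)=\theta+sy+Ky^2(1+o(1)),\qquad s=G'(x_4)D,\qquad K=\tfrac12e^{-t}bD^2 ,
\end{equation}
and $Q'(y)=s+2Ky(1+o(1))$.

\begin{lemma}\label{short}
Let $p=5$ and $\theta=0$, and let $\omega$ be small. Along the resulting curve of functions $H$:
\begin{enumerate}
\item $m_1$ has a simple zero at $t=-1+o(1)$, where $s\approx-1$, and no zero in $[-\frac34,-\frac14]$;
\item $m_2$ does not vanish;
\item $m_3$ has a zero in $(-\frac34,-\frac14)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{m1}), $m_1=1+s(1+o(1))$, and $s/(bD)\to1+t$. This gives (1). Next,
\begin{equation}\label{out1}
S'(0)=\rho s=E^{5c}\omega^{1/2}\big(A(t)^{-5/2}(1+t)+o(1)\big).
\end{equation}
Since $(t,\theta)$ are coordinates on the affine functions, $m_2$ is a nonzero multiple of $\frac{d}{dt}S'(0)$. The derivative of $A^{-5/2}(1+t)$ is $A^{-5/2}\big(1-\frac{5(1+t)^2}{2t}\big)>0$. This gives (2).

For (3) use the functions $H(u)=a+\rho u/(1+\kappa u)$. At $\kappa=0$ their variations span the polynomials of degree at most $2$. Take $(t,B,\log P)$ as coordinates. The first three conditions in (\ref{word}) determine $\kappa$, and $1+\kappa a\approx P^2B$. Then $H'(g(a))\approx\rho(P^2B)^{-2}$, while $H'\approx\rho$ at the other four points where it is evaluated. The quantity $S''(0)/S'(0)^2$ is asymptotic to $G''(x_4)/G'(x_4)^2$. So, up to factors depending only on $\omega$, the numbers $S(0)$, $S'(0)$ and $S''(0)/S'(0)^2$ converge to
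$$
P(B+te^t),\qquad \frac{P(1+t)}{B^2},\qquad \frac1{Pe^t(1+t)^2}.
$$
Take logarithms of the last two. At $B=A(t)$ the Jacobian determinant is
$$
P\det\begin{pmatrix} e^t(1+t)&1&0\\ \frac1{1+t}&-\frac2B&1\\ -\frac{3+t}{1+t}&0&-1\end{pmatrix}
=-P\,\frac{3t^2+6t+2}{t(1+t)} .
$$
It changes sign at $t=-1+1/\sqrt3$.
\end{proof}

To make $m_2$ vanish we follow the orbit (\ref{word}) three times.

\begin{lemma}\label{long}
Let $c=\frac{105}2$, $\nu=\frac72-9c=-469$ and $p=15$, and let $\omega$ be small. There is an analytic curve of functions $H$ as in (\ref{word}), with $x_4\approx1/e$ and a new parameter $t\in[-\frac34,-\frac14]$, such that
$$
x_5\approx E^\nu,\qquad x_{10}=E^\nu e^t,\qquad x_{15}=0,\qquad s\approx-KbE^\nu A(t).
$$
Along it $m_1\ne0$, and $m_2$ has a simple zero at $t=(\sqrt{13}-7)/6+o(1)$.
\end{lemma}

\begin{proof}
By (\ref{basic}) and (\ref{Q}) we can use $(s,\theta)$ as coordinates near $(0,0)$. Near $0$ we have $G^5=Q(\rho g)$. Put $y_*=\rho g(E^\nu e^t)\approx bE^\nu A(t)$. We must solve $Q(y_*)=0$ and $Q(\rho g(\theta))=E^\nu e^t$. Substitute $s=-Ky_*\zeta_1$ and $\theta=E^\nu(1-\zeta_2/(sb))$. Since $|s|b\asymp E^{7/2}\omega^{5/2}\gg1$, the equations become $\zeta_1=1+o(1)$ and $1+\zeta_2=e^t+o(1)$. This gives the curve.

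On the curve, $(G^5)'(x_5)\approx-sb$ and $(G^5)'(x_{10})\approx sb(1+t)$. Group the terms of (\ref{m1}) in fives. As $s\to0$, we get $m_1\approx-s^2b^2(1+t)\neq0$. Finally,
\begin{equation}\label{out2}
S'(0)\approx-\rho s^3b^2(1+t)\approx \mathrm{const}\cdot E^{21/2}\omega^{13/2}A(t)^3(1+t).
\end{equation}
The derivative of $A^3(1+t)$ is $A^3(3t^2+7t+3)/t$, which has a simple zero at the stated point.
\end{proof}

Let $H_1$ and $H_2$ lie on the curve of Lemma \ref{short} with $c=\frac{21}2$, with parameters $t_1$ near $-1$ and $t_2\in(-\frac34,-\frac14)$. Let $H_3$ lie on the curve of Lemma \ref{long}, with parameter $t_3$. Indices $j$ are taken modulo $3$, and $p_j,\rho_j,S_j$ refer to $H_j$. Put
$$
\Delta_j=\log\big(\rho_{j+1}/|S_j'(0)|\big),\qquad \Delta=(\Delta_1,\Delta_2,\Delta_3).
$$

\begin{prop}\label{choice}
For arbitrarily small $\omega^*$ there is $t^*=(t_1^*,t_2^*,t_3^*)$ such that the values $\Delta_j^*$ at $(t^*,\omega^*)$ are positive,
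\begin{equation}\label{third}
\Big|\prod_j m_3(H_j)e^{3\Delta_j^*}\Big|<\tfrac12\quad\text{at }(t^*,\omega^*),
\end{equation}
and $(t^*,\omega^*,1)$ is a nondegenerate zero of
$$
\Theta(t,\omega,\mu)=\Big(\prod_jm_1(H_j),\ \prod_jm_2(H_j),\ \Delta-\mu\Delta^*\Big)\in\mathbb R^5 .
$$
\end{prop}

\begin{proof}
Let $t_1(\omega)$ and $t_3(\omega)$ be the simple zeros of $m_1$ and $m_2$ given by the two lemmas. The other factors in the first two components of $\Theta$ do not vanish. With $t=t_2$, formulas (\ref{basic}), (\ref{out1}) and (\ref{out2}) give, up to $o(1)$,
\begin{gather*}
\Delta_1=-\tfrac12\log(eA(t)),\qquad \Delta_3=7\log(1/\omega)+\mathrm{const},\\
\Delta_2=\log(1/\omega)+\tfrac52\log A(t)-\log(1+t)+\tfrac12 .
\end{gather*}
These are positive. The zero of $\Theta$ is nondegenerate exactly when $u_1=\Delta_1/\Delta_3$ and $u_2=(\Delta_2-\Delta_3/7)/\Delta_1$ have nonzero Jacobian with respect to $(t,\omega)$.

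As $\omega\to0$, the function $u_2$ converges, with its $t$-derivative, to a nonconstant function of $t$. So it has a regular level curve along which $\omega\to0$. On this curve $u_1$ is positive and tends to $0$, so it is not constant. Hence, for arbitrarily small $\omega^*$, the Jacobian is a nonzero analytic function of $t$. Choose $t_2^*$ outside its zeros and so close to a zero of $m_3$ that (\ref{third}) holds.
\end{proof}

We now study the dynamics. The {\em models} are the three maps $G_j=H_j\circ g$, with $t_1=t_1(\omega)$ and $t_3=t_3(\omega)$, together with the {\em homogeneous} maps
$$
\pm\kappa g,\qquad E^c\omega^7\le\kappa\le E^c/\omega,\qquad c\in\{\tfrac{21}2,\tfrac{105}2\}.
$$
Every $\kappa$ between $|S_j'(0)|$ and $\rho_{j+1}$ is in one of these ranges. An orbit of a model stops when it reaches $(-\infty,0]$. It {\em escapes} if it reaches $(-\infty,0)$.

\begin{prop}\label{models}
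For small $\omega$ every model $G$ has the following properties.
\begin{enumerate}
\item[(a)] Every critical point escapes.
\item[(b)] The escaping points are dense. Every other point $x$ has an iterate with $|x(G^k)'(x)|>2G^k(x)$.
\item[(c)] For every $n$, some iterate of $G$ maps a compact subinterval of $[E^{n-2},E^n]$ onto a neighborhood of $[0,E^{n+1}]$.
\end{enumerate}
\end{prop}

\begin{proof}
The set $\{|g'|\le\omega/20\}$ is a union of intervals $Z_n=E^nZ_0$, where $Z_0$ converges to $\{e^t:|1+t|\le\frac1{20}\}$. For $x=E^ne^t\in Z_n$,
\begin{equation}\label{fold}
g(x)\approx(-1)^{n+1}\omega E^nA(t).
\end{equation}

\smallskip\noindent{\em Step 1: homogeneous models.} The image of $Z_n$ is either negative or of size $E^{n+c+o(1)}$. In the second case $g$ has opposite signs on $Z_n$ and on its image, because $c\equiv\frac12 \pmod 2$. So $Z_n$ escapes. Property (c) holds with the first iterate, by (\ref{fold}).

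Along an infinite orbit put $\tau=\log x/\log E$. Each step adds $c+\log|\sin\pi\tau|/\log E+o(1)$ to $\tau$, and $\tau$ stays in a fixed unit interval modulo $2$. Hence among any three consecutive points one has $|\sin\pi\tau|\le E^{-1/10}$. The logarithmic derivative $|xG'/G|=|g'(x)/\sin\pi\tau|$ is at least $\omega E^{1/10}/20$ at that point, and at least $\omega/20$ at the others. So $G^3$ expands logarithmic length by more than $2$ along infinite orbits.

At a point whose orbit ends at $0$ the inequality in (b) is trivial, and there are escaping points nearby. Thus an open interval without escaping points has all its iterates between consecutive zeros of $g$. This contradicts the expansion, and (b) follows.

\smallskip\noindent{\em Step 2: orbits that start near $a$.} From now on $G=G_j$. Say that a quantity has {\em order} $(m,i)$ if its absolute value is $E^m\omega^{i+o(1)}$. If two quantities have different orders, one is negligible compared with the other. By (\ref{basic}) and (\ref{Q}) we have the following table. Each term containing $y$ is given up to a factor $1+o(1)$, and the last two rows concern $G_3$ only.
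$$
\begin{array}{c|l|l}
k& G^k(a+y)&\text{valid for}\\ \hline
0& a+y&\text{all }y\\
2& x_3-\rho by&|y|\ll a\\
3& x_4+Dy&|y|\ll E/(\rho b)\\
4& x_5+sy+Ky^2&|y|\ll1/D\\
9& x_{10}-s^2by&|y|\ll E^\nu/|s|\\
14& -s^3b^2(1+t_3)y&|y|\ll E^\nu/(s^2b)
\end{array}
$$
The orders of $\rho$, $b$, $D$, $K$ are $(c,-\frac12)$, $(c,\frac12)$, $(3c,\frac12)$, $(7c,\frac32)$. The order of $s$ is $(0,0)$, $(4c,1)$, $(\frac72-c,2)$ for $j=1,2,3$ respectively.

The {\em thresholds} are the bounds in the last column and the number $|s|/K$. Suppose that the order of $y$ is not that of a threshold. In the last valid row a single term containing $y$ then dominates. We call the iterate in that row the {\em release} of $y$. Up to a factor $\asymp1$ and a sign, it equals $\beta y$, where
$$
\beta\in\{1,\ \rho b,\ D,\ s,\ s^2b,\ s^3b^2\}\qquad\text{or}\qquad \beta=Ky\ \text{ with }\ |Ky|\gg|s| .
$$
Each $\beta$ in the first list has order $(m,i)$ with $i\geq0$ and $i-m\in\mathbb Z$. In all cases the first entry of the order of $\beta$ is at least $\frac72-c$.

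Call a quantity {\em safe} if it has order $(m,i)$ with $2m\in\mathbb Z$, $i-m\in\mathbb Z$ and $i\ge1$. Every threshold has $i\le\frac12$. So a safe $y$ has a release, and the release is safe.

If $x>0$ is safe of order $(m,i)$, then $y=\rho g(x)$ has order $(m+c,i+\frac12)$ when $m\in\mathbb Z$, and $(m+c,i-\frac12)$ otherwise. So $y$ is safe. Therefore $x$ either escapes or has a safe iterate whose first entry is at least $m+\frac72$. Once $m\ge1$, the first row applies and each step adds $c$ to $m$. Within three such steps $m\equiv\frac32\pmod 2$, and the next iterate is negative. Thus {\em safe points escape}, after a number of steps bounded in terms of their order.

\smallskip\noindent{\em Step 3: proof of (a).} We show that $Z_n$ escapes unless $n=0$ and $j\ne2$. There is an absolute constant $n_0$ such that $G\approx\rho g$ where $|G|\geq E^{n_0}$, and $G^{p}\approx S'(0)g$ on $(0,E^{-n_0}]$, uniformly. So the argument of Step 1 covers all $n$ outside a fixed finite set, and we may fix $n$.

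For $x\in Z_n$, the number $y=\rho g(x)$ has order $(n+c,\frac12)$ and sign $(-1)^{n+1}$. This is the order of a threshold only in the following two cases.
\begin{itemize}
\item $n=0$. If $j=2$, then $G<0$ on $Z_0$ by (\ref{basic}) and (\ref{fold}). If $j\ne2$, the critical value on $Z_0$ is $v\approx-s^2/(4K)<0$.
\item $n=\nu$ and $j=3$. Then $Ky/|s|\approx A(t)/A(t_3)$ exceeds $1$ by a definite amount. So $Q(y)\asymp Ky^2$, which is safe.
\end{itemize}
In the remaining cases $y$ has a release. If it comes from the row $k=0$ or $k=2$ and is positive, its first entry is congruent to $\frac32$ modulo $2$ and is larger than $1$. Its image is then negative. In the other rows the release is safe, except when $j=1$ and $|y|\ll1/K$.

In this last case the release is $x'\approx-y$. If $x'>0$, then $n$ is even, and $y'=\rho g(x')$ is positive of order $(n+2c,0)$, with $y'\ll1/D$. The release of $y'$ is either $\approx-y'<0$, or $\approx Ky'^2$, which is safe.

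\smallskip\noindent{\em Step 4: proof of (c).} By (\ref{fold}), $\rho g$ maps a subinterval of $[E^{n-2},E^n]$ onto $[-y_0,y_0]$, where $y_0=\omega bE^{n-1}$ is safe. The release of $y_0$ has absolute value at least $E^{n+5/2+o(1)}$, and its row is valid on all of $[-y_0,y_0]$. If its dominant term is linear, (c) follows at once. If it is quadratic, the image also contains $v<0$, and (c) follows again. For large $|n|$ the release is the linear term of the first or of the last row, so the estimates are uniform in $n$.

\smallskip\noindent{\em Step 5: proof of (b).} Let $x$ have an infinite orbit. We claim that $|(G^k)'(x)|\ge2$ for some $k\le5$. By Step 3, $|G'|\ge b/20$ at the points of the orbit outside $Z_0$. So suppose that $x\in Z_0$, $j\neq2$ and $|G'(x)|<2$. Put $x'=G(x)$ and $y=\rho g(x')$. We have
$$
|G'(x)|\asymp\sqrt{b(x'-v)}\geq\sqrt{b|v|}\asymp|s|/D .
$$
Hence $x'=O(1/b)$ and $|y|\ll a$, and therefore $|(G^3)'(x')|\ge D/30$. If $G^3(x')\notin Z_0$, then $|(G^5)'(x)|\geq\mathrm{const}\cdot|s|b\gg1$. If $G^3(x')\in Z_0$, the row $k=2$ gives $\rho b|y|\ge1$, so $x'\ge1/(\rho^2b)$. Then $|G'(x)|\ge\mathrm{const}/\rho$ and $|(G^4)'(x)|\gg1$. This proves the claim.

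So derivatives grow at a uniform exponential rate along infinite orbits. This gives unbounded logarithmic expansion along orbits that return infinitely often to a bounded set. Along orbits tending to infinity, the three-step estimate of Step 1 applies. Now (b) follows as in Step 1.
\end{proof}

We fix $(t^*,\omega^*)$ so that Propositions \ref{choice} and \ref{models} both hold. From now on $H_j$ and the models refer to these values, and constants may depend on them.

\section{An attracting cycle of renormalization}

Fix a large number $R$, and let $\mathcal H$ be the Hardy space of functions on the disc $|u|<2R$ with real Taylor coefficients. For some $\delta>0$, the map $H\mapsto S_j(H)=(H\circ g_\alpha)^{p_j-1}\circ H$ takes a neighborhood of $H_j$ in $\mathcal H$ into the bounded holomorphic functions on $|u|<2\delta$. It is analytic in $H$, and also in $(\alpha,\omega)$ near $(1,\omega^*)$. Given integers $n_j$, put $\lambda_j=E^{-n_j}$, $\epsilon_j=(-1)^{n_j}$ and
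$$
\Ren_j(H)(u)=\lambda_j^{-1}S_j(H)(\epsilon_j\lambda_j^\alpha u).
$$
Then $\Ren_j(H)\circ g_\alpha(x)=\lambda_j^{-1}G^{p_j}(\lambda_jx)$.

\begin{thm}\label{cycle}
For every large integer $N$ there are $\alpha<1$, $\omega$, integers $n_j$ and functions $H_j^*\in\mathcal H$ such that:
\begin{enumerate}
\item $\Ren_j(H_j^*)=H_{j+1}^*$;
\item as $N\to\infty$, $(\alpha,\omega,H_j^*,\lambda_j,\lambda_j^{\alpha-1})\to(1,\omega^*,H_j,0,e^{\Delta_j^*})$;
\item if $L_j=D\Ren_j(H_j^*)$ and $L=L_3L_2L_1$, then $L^k\to0$ in the operator norm of $C^2[-R,R]$.
\end{enumerate}
\end{thm}

\begin{proof}
Choose $n_j=N\Delta_j^*+O(1)$ so that $\epsilon_j$ is the sign of $S_j(H_j)'(0)$. Let $(t,\omega,\mu)$ vary near $(t^*,\omega^*,1)$, and put $\alpha=1-\mu\omega/(\pi N)$. Then $\lambda_j\to0$ and $\lambda_j^{\alpha-1}\to e^{\mu\Delta_j^*}$. In this proof $o(1)$ refers to $N\to\infty$ and is uniform in $(t,\omega,\mu)$.

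On the affine functions near $H_j$ we use the coordinates $t_j$ and $\theta_j=x_{p_j}$, computed with $\alpha=1$. Write $H_j^*$ as the affine function with coordinates $(t_j,\theta_j)$ plus a function $h_j=O(u^2)$. First impose all of (1) except the equality of the linear coefficients. These equations for $(\theta_j,h_j)$ read
$$
S_j(H_j^*)(0)=\lambda_jH_{j+1}^*(0),\qquad h_{j+1}=\text{the nonlinear part of }\Ren_j(H_j^*).
$$
Their right sides, and the derivatives of these, are $O(\lambda_j^{2\alpha-1})$. The limit system has a triangular invertible derivative. So the implicit function theorem gives a solution $(\theta_j,h_j)=o(1)$, continuous in $(t,\omega,\mu)$. The equations for the linear coefficients now take the form
\begin{equation}\label{lin}
\Delta-\mu\Delta^*+o(1)=0 .
\end{equation}

The operator $L_j$ on $\mathcal H$ is $DS_j$ followed by the diagonal operator which multiplies the $n$-th Taylor coefficient by $\lambda_j^{-1}(\epsilon_j\lambda_j^\alpha)^n$. It is therefore of trace class, and
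$$
\det(I-zL)=\sum_{k\ge0}(-z)^kc_k,\qquad c_k=\operatorname{tr}\textstyle\bigwedge^kL .
$$
Divide the $k$-th exterior power of the diagonal operator by its entry on $1\wedge u\wedge\dots\wedge u^{k-1}$. The result converges in trace norm to the projection on that vector. Hence, for fixed $k$,
\begin{equation}\label{ck}
c_k=\pm\Big(\prod_j\lambda_j^{\alpha k(k-1)/2-k}\Big)\Big(\prod_jm_k+o(1)\Big),
\end{equation}
where the $j$-th factor $m_k$ is evaluated at the affine function with parameters $(t_j,\omega)$. Also, the trace norm of $\bigwedge^kL_j$ is at most $(C/\lambda_j)^k(C\lambda_j^\alpha)^{k(k-1)/2}$. So $\sum_{k\ge4}|c_k|=o(1)$.

Consider the five equations $c_1=0$, $c_2=0$ and (\ref{lin}). After the prefactors in (\ref{ck}) are removed, their left sides are continuous and converge uniformly to $\Theta$. By Proposition \ref{choice} and Brouwer degree, they have solutions converging to $(t^*,\omega^*,1)$. This gives (1) and (2). At these solutions (\ref{third}) and (\ref{ck}) give $|c_3|<\frac12$ for large $N$. So $\det(I-zL)$ has no zero with $|z|\le1$, and $L$ has spectral radius less than $1$ on $\mathcal H$.

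It remains to pass to $C^2$. The function $L_jv$ is a sum of $p_j$ terms of the form $\lambda_j^{-1}w(\lambda_j^\alpha u)\,v(\psi(\lambda_j^\alpha u))$, with $w$ and $\psi$ holomorphic and uniformly bounded near $0$. In each term replace $v$ by its first-order Taylor polynomial at $\psi(0)$. This defines a bounded operator from $C^2$ to $\mathcal H$, and the remainder has norm $O(\lambda_j^{2\alpha-1})$ on $C^2$. Thus $L=L'+L''$, where $L':C^2\to\mathcal H$ is bounded and $\|L''\|_{C^2}\le\frac12$. Now (3) follows from
$$
L^k=(L'')^k+\sum_{i<k}L^{k-1-i}L'(L'')^i .\qedhere
$$
\end{proof}

\section{Proof of Theorem \ref{thA}}

The constants are chosen in this order: a large integer $m$, a large $R\in E^{2\mathbb N-1/2}$, a large $N$, a small $\eta>0$, and finally the neighborhood $\mathcal U$.

We first define $X$. Take $\omega$ as in Theorem \ref{cycle}, and an irrational $\alpha$ within $\eta$ of the value given there. In coordinates $(\xi,w)\in\mathbb R\times\mathbb C$ let $X$ be the linear field
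$$
\dot\xi=\xi,\qquad \dot w=-(\alpha+i\omega)w
$$
on a large neighborhood of the box $\{|\xi|\le\ell,\ |w|\le\ell^\alpha\}$, where $\ell$ is a large even power of $E$. Let $\sigma$ be the origin. Parametrize the side of the box by $(\xi,w)=(x,\ell^\alpha e^{i\varphi})$. A point of the side with $x>0$ reaches the top face at
$$
w=\Pi(x,\varphi)=x^{\alpha+i\omega}e^{i\varphi}.
$$
Points with $x=0$ converge to $\sigma$, and points with $x<0$ leave through the bottom. Note that $\im\Pi(x,0)=g_\alpha(x)$.

Attach a flow tube which takes the disc $|w|\le R$ of the top face back to the side, with transition map
$$
\Phi_1(w)=\big(H_1^*(\im w),\ \pm\eta\re w/(2R)\big).
$$
This map is an embedding because $H_1^*$ is nearly affine. The sign is chosen to match orientations, so the construction takes place in a ball of $M$. Extend $X$ smoothly to $M$. Let $U$ be the union of the box and of the part of the tube over $|w|\le R^\alpha$.

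Since $\alpha$ is irrational, $\sigma$ has no resonances. We use Sternberg's theorem with continuous dependence \cite{St,Bo}: there is $r_0$ such that every $Y$ that is $C^{r_0}$ close to $X$ is linear on a fixed neighborhood of $\sigma$, in a chart that is $C^4$ close to the given one. We take the box inside this neighborhood. After a constant change of time and a small adjustment of the sections, $Y$ has the same description as $X$, with nearby exponents $(\alpha,\omega)$ and a $C^4$ close map $\Phi_1$. From now on $E$, $g$, $\lambda_j$ and $\Pi$ are defined with the exponents of $Y$. The return map of $Y$ is
$$
T=\Phi_1\circ\Pi\qquad\text{on}\qquad \Sigma=\{0<x\le R,\ |\varphi|\le\eta\}.
$$

Extend $p_n,\lambda_n,\epsilon_n,H_n^*$ periodically in $n$. Define, on $|w|\le R$,
$$
T_n=\Phi_n\circ\Pi,\qquad
\Phi_{n+1}(w)=\operatorname{diag}(\lambda_n^{-1},1)\circ T_n^{p_n-1}\circ\Phi_n(\epsilon_n\lambda_n^\alpha w).
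$$
Since $\Pi(\lambda_nx,\varphi)=\epsilon_n\lambda_n^\alpha\Pi(x,\varphi)$, the map $T_{n+1}$ is $T_n^{p_n}$ with $x$ rescaled by $\lambda_n$. So each $T_n$ is a rescaled iterate of $T$.

\begin{lemma}\label{persist}
Fix $N$ large and $\varepsilon>0$. If $\eta$ and $\mathcal U$ are small, then for every $Y\in\mathcal U$ all the maps $\Phi_n$ are defined, and
$$
\|\Phi_n-(H_n^*\circ\im,\,0)\|_{C^2}\le\varepsilon\qquad\text{for all }n\ge1 .
$$
\end{lemma}

\begin{proof}
We may assume that $\varepsilon$ is small. Write $\Phi_n=(f_n,h_n)$ and $F_n(u)=f_n(iu)$. Let $\vartheta_n$ be the ratio of the derivatives of $f_n$ in the directions $\re w$ and $\im w$. As long as the stated inequality holds, $\Phi_{n+1}$ is defined and we have the following estimates, with $C$ independent of $N$.
\begin{itemize}
\item If the derivatives of orders $3$ and $4$ of $\Phi_n$ are at most $1$, those of $\Phi_{n+1}$ are at most $C\lambda_n^{3\alpha-1}\le1$.
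\item We have $h_{n+1}=h_n\circ\psi_n$ with $\|D\psi_n\|\le C\lambda_n^\alpha\le\frac12$. So $|h_n|\le\eta$ and $\|Dh_n\|\le2^{1-n}\eta$.
\item The differential of $f_{n+1}$ is proportional to $W_x\,df_n+W_\varphi\,dh_n$, where $W$ is the first component of $T_n^{p_n-1}$ and $W_x$ is bounded away from $0$. So $\|\vartheta_{n+1}\|\le\|\vartheta_n\|+C\|Dh_n\|$, and $\|\vartheta_n\|=O(\eta)$.
\end{itemize}
Thus $\Phi_n-(F_n\circ\im,0)$ is $O(\eta)$ in $C^0$ and bounded in $C^4$. By interpolation it is $O(\sqrt\eta)$ in $C^2$. Consequently
$$
F_{n+1}=\Ren_n(F_n)+e_n,
$$
where $\Ren_n$ has the exponents of Theorem \ref{cycle}, and $\|e_n\|_{C^2}\to0$ uniformly as $\eta$ and $\mathcal U$ shrink.

On bounded subsets of $C^4$, Taylor's formula and interpolation give
$$
\|\Ren_n(H_n^*+v)-H_{n+1}^*-L_nv\|_{C^2}=O(\|v\|_{C^3}\|v\|_{C^2})=o(\|v\|_{C^2}).
$$
Choose $k$ with $\|L^k\|_{C^2}\le\frac14$. Then choose $\varepsilon'$ much smaller than $\varepsilon$, and then $\eta$ and $\mathcal U$. If $n\equiv1\pmod3$ and $\|F_n-H_1^*\|_{C^2}\le\varepsilon'$, the stated inequality holds for the next $3k$ indices, and $\|F_{n+3k}-H_1^*\|_{C^2}\le\varepsilon'$. Induction completes the proof.
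\end{proof}

A point {\em escapes} under $T$ if one of its iterates has $x<0$ or $x>R$. Its orbit under the flow then leaves $U$. By the choice of $R$, the points with $R/2\le x\le R$ are mapped into $x<0$. Let $\Gamma$ be the set of points of the closure of $\Sigma$ which do not escape. Their orbits are infinite or end on $\{x=0\}$.

A $C^1$ arc in $\{|\varphi|\le\eta\}$ is {\em horizontal} if $|d\varphi|\le\sqrt\eta\,|dx|$ along it. We measure such arcs by the variation of $\log x$.

\begin{lemma}\label{scales}
The constants can be chosen so that the following holds for all $Y\in\mathcal U$, with $c_0,\varepsilon_0>0$ independent of $N$ and $\eta$.
\begin{enumerate}
\item[(A)] The points of $\Sigma$ with $|g'(x)|\le c_0$ escape.
\item[(B)] If all points of a horizontal arc have infinite orbits, then the arc is shorter than $\varepsilon_0$ and has an iterate at least twice as long.
\item[(C)] If $E^n\le R$ and the $x$-projection of a curve contains $(0,E^n]$, then a subcurve has an iterate whose projection contains $[0,E^{n+1}]$.
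\end{enumerate}
\end{lemma}

\begin{proof}
Fix a model and a compact interval of values of $x$. By Proposition \ref{models} and compactness there are $c_0$ and $\varepsilon_0$ with three properties on this interval. The points with $|g'|\le 2c_0$ escape. Each interval of length $\varepsilon_0$ contains one of finitely many escaping intervals. Each interval of length at most $\varepsilon_0$ either escapes, or satisfies the strict inequality in (b) for one common iterate.

These statements and (c) involve boundedly many iterates, with intermediate points in a compact subset of $(0,\infty)$. They persist, along curves, for maps of $(x,\varphi)$ whose first component is $C^1$ close to the model along horizontal arcs on that compact set. Here we use that horizontal arcs stay horizontal away from the folds; this is checked in (\ref{cone}) below. So it suffices to show that at each scale some iterate of $T$ is close to a model.

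Consider first a scale $h=E^{-i}$ with $E^m\lambda_n\le h\le E^{-m}$, in the coordinate of $T_n$. By Lemma \ref{persist}, the first component of $T_n^{p_n-1}\circ\Phi_n$ near $w=0$ is
$$
O(\lambda_n)+\big(S_n(H_n)'(0)+o(1)\big)\im w+o(1)\re w+O(|w|^2).
$$
Here $o(1)$ is small when $N$ is large and $\eta$ is small. Therefore the first component of $T_n^{p_n}(hx,\varphi)$, divided by $h$, is $C^1$ close on compact sets to $\pm\kappa g(x)$, where $\kappa=|S_n(H_n)'(0)|h^{\alpha-1}$. The error is $O(E^{-m/2})+o(1)$. By Theorem \ref{cycle}(2), $\kappa$ lies between $|S_n(H_n)'(0)|$ and $\rho_{n+1}+o(1)$. So this is a homogeneous model.

In the same way, $T$ is close to $\pm\rho_1g$ at the scales between $E^m$ and $R$. At these scales an orbit that exceeds $R$ escapes, and (c) uses only one iterate. The homogeneous models form a compact family, so one large $m$ serves for all these scales.

The remaining scales lie between $E^{-m}$ and $E^m$ in the coordinate of some $T_n$. There we use the model $G_n$. Choose $R$ larger than all intermediate points needed for this compact range, then $N$ large, and then $\eta$ and $\mathcal U$ small.
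\end{proof}

Where $|g'(x)|\ge c_0/2$, the point $w=\Pi(x,\varphi)$ satisfies
\begin{equation}\label{cone}
dw=w\big((\alpha+i\omega)\,d\log x+i\,d\varphi\big),\qquad |\im((\alpha+i\omega)w)|\ge c_0|w|/4 .
\end{equation}
Moreover $df_1=(H_1^*)'\,\im dw+O(\eta)|dw|$ and $|dh_1|\le\eta|dw|$. So $T$ sends horizontal vectors at such points to nonzero vectors of slope $O(\eta)$. By (A), horizontal arcs remain horizontal near the orbit of any point of $\Gamma$.

A {\em vertical} curve is either $\{x=0\}$, or a graph over $|\varphi|\le\eta$ on which $\log x$ is $C_1$-Lipschitz in $\varphi$. The constant $C_1$ is fixed in the next proof.

\begin{lemma}\label{stable}
Through each $z\in\Gamma$ passes a vertical curve $V(z)\subset\Gamma$ whose $k$-th iterate, as long as it is defined, has diameter at most $C2^{-k}$. The constant $C$ does not depend on $z$.
\end{lemma}

\begin{proof}
Let $z\in\Gamma\cap\Sigma$, and let $x=\chi(\varphi)$ be a vertical curve through $T(z)$. Its preimage is given by $(f_1-\chi\circ h_1)\circ\Pi=0$. By (\ref{cone}), near $z$ the left side varies monotonically in $\log x$, at a rate at least $\mathrm{const}\cdot c_0|w|$. Its rate of variation in $\varphi$ is $O(|w|)$. The term $\chi\circ h_1$ contributes only $O(C_1R\eta|w|)$ to these rates.

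Take $C_1$ to be a large multiple of $1/c_0$, and then $\eta$ small. The preimage then contains a vertical curve through $z$. Along this curve $T$ contracts $\varphi$ by a factor $O(\eta)\le\frac12$. If the orbit of $z$ is finite, pull back $\{x=0\}$. Otherwise, pull back vertical segments through $T^k(z)$ and take a limit by the Arzel\`a--Ascoli theorem.
\end{proof}

\begin{lemma}\label{cross}
Let $J$ be an open horizontal arc meeting $\Gamma$. Then an iterate of some subarc of $J$ crosses $\{x=0\}$. Moreover, for every $z\in\Gamma$, some point of $J$ has an iterate in $V(z)$.
\end{lemma}

\begin{proof}
Suppose that no orbit starting in $J$ ends on $\{x=0\}$. Then $J$ contains a point with an infinite orbit. Repeated use of (B) shows that it also contains an escaping point. Take the first iterate of $J$ that is not contained in $\Sigma$. It is connected and misses $\{x=0\}$, so it joins a point of $\Gamma$ to the line $x=R/2$ inside $\Sigma$. The image of this piece joins $x>0$ to $x<0$, a contradiction.

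So some orbit starting in $J$ ends on $\{x=0\}$, and a horizontal iterate of a small subarc crosses this line. Applying (C) finitely many times, we obtain an iterate of a subarc which joins $x=0$ to $x=R$ inside $|\varphi|\le\eta$. It meets every curve $V(z)$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thA}.}
The orbits of $X$ that stay in $U$ meet the side of the box only in $\Gamma$, where $x<R/2$. So $\Lambda(X)$ lies in the interior of $U$. By upper semicontinuity the same holds for $\Lambda(Y)$. The only singularity of $\Lambda(Y)$ is the continuation of $\sigma$, a saddle-focus. Every other orbit in $\Lambda(Y)$ is either the upper unstable separatrix of $\sigma$, or the orbit of a point of $\Gamma$ with an infinite backward $T$-orbit.

Next to each large zero of $g$ the model $G_1$ has a fixed point with derivative close to $\pm b$. Since the second component of $T$ is $C^1$ small near such a point, $T$ has a hyperbolic saddle fixed point $q$. Its local unstable manifold is horizontal, and $V(q)$ is a local stable manifold. Let $\mathcal C\subset\Lambda(Y)$ be the homoclinic class of the periodic orbit of $Y$ through $q$. We show that $\mathcal C=\Lambda(Y)$.

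Let $z\in\Gamma$ have an infinite backward orbit. By Lemma \ref{cross}, $W^u(q)$ meets $V(T^{-k}z)$. By Lemma \ref{stable}, $W^u(q)$ then contains a point $z'\in\Gamma$ within $C2^{-k}$ of $z$. Small arcs of $W^u(q)$ around $z'$ are horizontal. By Lemma \ref{cross}, each of them contains a point with an iterate in $V(q)$. At that iterate $W^u(q)$ is horizontal and $V(q)$ is vertical, so the homoclinic point is transverse. Hence $z'\in\mathcal C$. Letting $k\to\infty$ gives $z\in\mathcal C$.

By Lemma \ref{cross}, $W^u(q)$ crosses $\{x=0\}$. The same argument shows that transverse homoclinic points accumulate on the crossing from the side $x>0$. Their orbits accumulate on $\sigma$ and on its upper separatrix. So these also lie in $\mathcal C$, and (1) and (2) are proved.

The lower separatrix of $\sigma$ leaves $U$, so $\Lambda(Y)$ is not an attractor. The stable manifold of $\sigma$ meets the side of the box in a whole circle, and the tube reaches only a short arc of this circle. So $\Lambda(Y)$ does not contain that manifold and is not a repeller.

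Finally, suppose that $T_{\Lambda(Y)}M=F^1\oplus F^2$ is dominated. At $\sigma$ the bundle $F^1$ must be the stable plane and $F^2$ the unstable line. On a periodic saddle $F^1$ then contains the direction of the flow. By density of these saddles, $Y\in F^1$ on all of $\Lambda(Y)$. But along the upper separatrix the direction of $Y$ converges to $F^2_\sigma$ in backward time. This contradiction proves (3). \qed

\begin{thebibliography}{ABMR}

\bibitem[ABMR]{ABMR} A. Arbieto, W. Britto, C. A. Morales, E. Rego, {\em Robust transitivity without sectional-hyperbolicity}, arXiv:2603.16476.

\bibitem[AP]{AP} A. Arroyo, E. R. Pujals, {\em Dynamical properties of singular-hyperbolic attractors}, Discrete Contin. Dyn. Syst. 19 (2007), 67--87.

\bibitem[Bo]{Bo} P. Bonckaert, {\em On the continuous dependence of the smooth change of coordinates in parametrized normal form theorems}, J. Differential Equations 106 (1993), 107--120.

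\bibitem[CY]{CY} S. Crovisier, D. Yang, {\em Robust transitivity of singular hyperbolic attractors}, Math. Z. 298 (2021), 469--488.

\bibitem[Do]{Do} C. I. Doering, {\em Persistently transitive vector fields on three-dimensional manifolds}, Pitman Res. Notes Math. Ser. 160 (1987), 59--89.

\bibitem[Fe]{Fe} M. J. Feigenbaum, {\em Quantitative universality for a class of nonlinear transformations}, J. Statist. Phys. 19 (1978), 25--52.

\bibitem[Ma]{Ma} R. Ma\~n\'e, {\em An ergodic closing lemma}, Ann. of Math. 116 (1982), 503--540.

\bibitem[MP]{MP} C. A. Morales, M. J. Pacifico, {\em Sufficient conditions for robustness of attractors}, Pacific J. Math. 216 (2004), 327--342.

\bibitem[MPP]{MPP} C. A. Morales, M. J. Pacifico, E. R. Pujals, {\em Robust transitive singular sets for 3-flows are partially hyperbolic attractors or repellers}, Ann. of Math. 160 (2004), 375--432.

\bibitem[OS]{OS} I. M. Ovsyannikov, L. P. Shilnikov, {\em On systems with a saddle-focus homoclinic curve}, Math. USSR Sb. 58 (1987), 557--574.

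\bibitem[PRV]{PRV} M. J. Pacifico, A. Rovella, M. Viana, {\em Infinite-modal maps with global chaotic behavior}, Ann. of Math. 148 (1998), 441--484.

\bibitem[Ro]{Ro} A. Rovella, {\em The dynamics of perturbations of the contracting Lorenz attractor}, Bol. Soc. Brasil. Mat. 24 (1993), 233--259.

\bibitem[Ru]{Ru} D. Ruelle, {\em Zeta-functions for expanding maps and Anosov flows}, Invent. Math. 34 (1976), 231--242.

\bibitem[Sh]{Sh} L. P. Shilnikov, {\em A case of the existence of a denumerable set of periodic motions}, Soviet Math. Dokl. 6 (1965), 163--166.

\bibitem[St]{St} S. Sternberg, {\em On the structure of local homeomorphisms of euclidean $n$-space, II}, Amer. J. Math. 80 (1958), 623--631.

\bibitem[TS]{TS} D. V. Turaev, L. P. Shilnikov, {\em An example of a wild strange attractor}, Sb. Math. 189 (1998), 291--314.

\end{thebibliography}

\end{document}
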